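\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Dc}{\mathcal D}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\hc}{\widehat c}
\newcommand{\hb}{\widehat\beta}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
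\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Betti numbers and percolation]{On the total Betti numbers and the percolation of the nodal set of random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotics of all the Betti numbers of the whole nodal set, for stationary Gaussian fields and for Gaussian ensembles on Riemannian manifolds, including Kostlan's. We also show that the nodal set of an isotropic field percolates in every dimension $d\ge 3$, assuming only moment conditions on the spectral measure. For monochromatic random waves this was conjectured by Sarnak. We deduce that, for such fields, the large components carry a positive proportion of every Betti number of degree $1\le i\le d-2$, so that the global asymptotic constant strictly exceeds the local one found by Wigman.
\end{abstract}

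\maketitle

\section{Introduction}

\subsection{Betti numbers of the whole nodal set: Euclidean case}

Consider a centred stationary Gaussian field $F$ of unit variance on $\R^d$, $d\ge2$, with covariance function $\kappa$, spectral measure $\rho$ and nodal set $\Zc_F=F^{-1}(0)$. We write $b_i$ for the $i$'th Betti number over a fixed field of coefficients. There are two ways to measure the topology of $\Zc_F$ in the ball $B(R)$:
\[
\beta_i(R)=\sum_{\gamma\subseteq B(R)}b_i(\gamma),\qquad\qquad \hb_i(R)=b_i\big(\Zc_F\cap\overline{B(R)}\big).
\]
The sum is over the components $\gamma$ of $\Zc_F$ contained in the ball. The second quantity also accounts for the components that reach its boundary, and in particular for the unbounded (``percolating'') ones.

\begin{definition}[Axioms on $F$]\leavevmode
\begin{itemize}
\item[$(\rho1)$] The measure $\rho$ has no atoms.
\item[$(\rho2)$] $\int|\lambda|^p\,d\rho(\lambda)<\infty$ for some $p>6$.
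\item[$(\rho3)$] No linear hyperplane contains the support of $\rho$.
\item[(I)] $\rho$ is rotation invariant, and $\int|\lambda|^p\,d\rho(\lambda)<\infty$ for every $p\ge-1$.
\end{itemize}
\end{definition}

The first three axioms come from the work of Nazarov and Sodin \cite{So,NS}, and (I) implies all of them. Axiom (I) holds for the Bargmann-Fock field, with $\kappa(x)=e^{-|x|^2/2}$. It also holds for Berry's monochromatic random waves and for the band-limited fields, where $\rho$ is uniform on a sphere, a spherical shell or a ball.

Under $(\rho2)$ and $(\rho3)$, Wigman \cite{W} proved that
\begin{equation}\label{eq:W}
\E[\beta_i(R)]=c_i\vol B(R)+o(R^d)
\end{equation}
for some $c_i=c_i(F)\ge0$, with convergence in mean under $(\rho1)$. The case $i=0$ goes back to Nazarov and Sodin. Our first theorem treats the whole nodal set and, under (I), says exactly when \eqref{eq:W} misses a positive proportion of its topology.

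\begin{theorem}\label{thm:Euclid}
Let $F$ satisfy $(\rho2)$ and $(\rho3)$, and let $0\le i\le d-1$.
\begin{enumerate}[a.]
\item There is a number $\hc_i=\hc_i(F)\ge c_i$ such that
\[
\E[\hb_i(R)]=\hc_i\vol B(R)+o(R^d),\qquad \E\big[b_i(\Zc_F\cap[0,R]^d)\big]=\hc_iR^d+O(R^{d-1}).
\]
\item If $(\rho1)$ holds, then $\hb_i(R)/\vol B(R)\to\hc_i$ in mean.
\item We have $\hc_i=\hc_{d-1-i}$, and $\hc_i=c_i$ for $i\in\{0,d-1\}$.
\item If {\rm(I)} holds and $1\le i\le d-2$, then $\hc_i>c_i$.
\end{enumerate}
\end{theorem}

Part d rests on the existence of percolating components, which is the hardest result of this paper. We identify $\R^3$ with $\R^3\times\{0\}\subseteq\R^d$.

\begin{theorem}\label{thm:perc}
Let $d\ge3$ and let $F$ satisfy {\rm(I)}. For every $t_0>0$ there is $\delta>0$ such that a.s.\ both $\{F>\delta\}$ and $\{F<-\delta\}$ contain unbounded connected subsets of the slab $\R^2\times[0,t_0]$. Moreover, for every $|\ell|\le\delta$, the level set $\{F=\ell\}\cap\R^3$ a.s.\ has an unbounded component.
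\end{theorem}

\subsection{Motivation and background}

The Kostlan polynomial $P_n$ is the Gaussian homogeneous polynomial of degree $n$ in $d+1$ variables with covariance $\br{x,y}^n$. Gayet and Welschinger \cite{GW1,GW2} proved that each expected Betti number of its zero set in $\R\mathrm P^d$ lies between two positive multiples of $n^{d/2}$. The problem of an asymptotic law is raised in \cite{W}, where the giant components are identified as the obstacle. Lin \cite{Lin} studied zero sets of higher codimension and met the same obstacle. The central limit theorems of Hirsch and Lachi\`eze-Rey \cite{HL} for Betti numbers of excursion sets also concern only the components that avoid the boundary.

Numerical experiments suggest that a giant nodal component exists for $d\ge3$, see \cite{SW,W}. For monochromatic waves, the last assertion of Theorem \ref{thm:perc} is Sarnak's conjecture \cite{Sa}, in the form recorded in \cite[\S1.2]{DRRV}. Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV} proved percolation, in sufficiently thick slabs, for a class of positively correlated fields with rapidly decaying correlations, which includes the Bargmann-Fock field. Rivera \cite{Ri} deduced Sarnak's conjecture for sufficiently large $d$. To our knowledge these are the best previous results; see also the recent account in \cite{Mc}. They do not cover the monochromatic wave in $\R^3$, whose covariance $\sin|x|/|x|$ is neither positive nor integrable.

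\subsection{Total Betti numbers on Riemannian manifolds}

Let $\M$ be a closed Riemannian $d$-manifold, and let $\{f_L\}$ be centred Gaussian fields of unit variance on $\M$, indexed by a sequence $L\to\infty$. For $x\in\M$ put $f_{x,L}(u)=f_L(\exp_x(u/L))$, where $u\in T_x\M\cong\R^d$, and let $\kappa_{x,L}(u,v)$ be the covariance of this field. The following is the setting of \cite{So,W}.

\begin{definition}[Admissible ensembles]
The ensemble $\{f_L\}$ is \emph{admissible} if:
\begin{enumerate}
\item For every $R$ and all large $L$, uniformly in $L$, $x\in\M$ and $|u|,|v|\le R$, the derivatives of $\kappa_{x,L}(u,v)$ of order at most $3$ in each variable are continuous and bounded, and $\E[(\partial_ef_{x,L}(u))^2]$ is bounded away from zero over all unit vectors $e$.
\item For almost every $x$, the kernels $\kappa_{x,L}$ converge locally uniformly to the covariance of a stationary field $F_x$ satisfying $(\rho2)$ and $(\rho3)$.
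\end{enumerate}
\end{definition}

In this setting \cite{W} gives a law of large numbers, in probability, for the components inside a geodesic ball of radius $R/L$. We obtain a global law, in mean.

\begin{theorem}\label{thm:global}
Let $\{f_L\}$ be admissible and $0\le i\le d-1$. Then
\[
\lim_{L\to\infty}\frac{\E[b_i(f_L^{-1}(0))]}{L^d}=\int_\M\hc_i(F_x)\,dx .
\]
If almost every $F_x$ satisfies $(\rho1)$, then $L^{-d}b_i(f_L^{-1}(0))$ converges to this number in mean.
\end{theorem}

\begin{corollary}\label{cor:Kostlan}
Let $\Zc_n\subseteq\R\mathrm P^d$ be the zero set of $P_n$, and let $c_i,\hc_i$ be the constants of the Bargmann-Fock field. Then $n^{-d/2}b_i(\Zc_n)\to\hc_i\vol(\R\mathrm P^d)$ in mean, and $\hc_i>c_i$ if and only if $1\le i\le d-2$.
\end{corollary}

It is asked in \cite[\S2.2]{W} whether $\E[b_i(f_L^{-1}(0))]\sim c_i\vol(\M)L^d$. Suppose that $F_x$ does not depend on $x$ and satisfies (I), as is the case for Kostlan polynomials, spherical harmonics and band-limited functions. Then the answer is yes for $i\in\{0,d-1\}$, and no for every other $i$.

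\section{Outline of the proofs and discussion}

\subsection{Outline of the proofs}

To prove that the limits exist, we cut the nodal set along a grid and keep all the pieces. An exact sequence bounds the change in a Betti number by the topology of the cuts, however large the components are. This near-additivity has been used for random geometric complexes in \cite{YSA,GTT}. We bound the topology of the cuts by Morse theory and the Kac-Rice method, as in \cite{GW2,W}.

For Theorem \ref{thm:perc} we start from the restriction of $F$ to a plane, which is critical at level $0$ by the work of Muirhead, Rivera and Vanneuville \cite{MRV}. We use their scheme, which combines Chatterjee's superconcentration \cite{Ch} with Tassion's gluing argument \cite{Ta}. Averaging over translations, in the spirit of Bollob\'as and Riordan \cite{BR}, makes it quantitative: along a sequence of scales $R$, long rectangles are crossed at level $-C/\sqrt{\log R}$.

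We then bend the plane by $t=A/\sqrt{\log R}$ wherever the normal derivative of $F$ is large and positive. This is an enhancement in the sense of Aizenman and Grimmett \cite{AG}. Their local surgery is not available for analytic fields, and we replace it by two arguments. First, we bound the gain from below by a band-limited field of positive mean, built from a minorant of Beurling-Selberg type. Such a field can be absorbed into the planar field by a Cameron-Martin shift. Second, we show that near the pivotal point of a crossing the field is $o(\sqrt{\log R})$, which makes that shift asymptotically free. It follows that bending raises the crossing level by $(m+o(1))t$, with $m>0$ independent of $A$. For large $A$ the level becomes positive, and a renormalisation produces an unbounded cluster.

Finally, for Theorem \ref{thm:Euclid}d we attach two linked spheres to unbounded nodal domains of opposite signs.

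\subsection{Discussion}

We give no explicit values for $\delta$ or $\hc_i-c_i$. We also do not prove that the excess topology on $\M$ belongs to a single giant component, as the numerics suggest. That would need a local uniqueness statement for the percolating component.

Throughout, $c$ and $C$ denote positive constants that may change from line to line.

\section{Proof of Theorem \ref{thm:Euclid}a--c and Theorem \ref{thm:global}}

\subsection{Auxiliary lemmas}

By a polytope we mean a compact simple convex polytope in $\R^d$, of any dimension. A centred Gaussian field $f$ of unit variance is \emph{$C_0$-regular} on a polytope $P$ if two conditions hold on the $1$-neighbourhood of $P$: the derivatives of its covariance of order at most $3$ in each variable are continuous and bounded by $C_0$, and $\E[(\partial_ef)^2]\ge1/C_0$ for unit vectors $e$. By Kolmogorov's theorem \cite[Appendix A]{NS}, each moment of $\|f\|_{C^{2,1/2}(P)}$ is then bounded in terms of $C_0$ and $P$. Write
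\[
X_i(P)=b_i(f^{-1}(0)\cap P),\qquad X(P)=\sum_iX_i(P),\qquad Q_r=[0,r]^d .
\]

\begin{lemma}[Upper bound]\label{lem:Morse}
Let $f$ be $C_0$-regular on $P$. Then a.s.\ $0$ is a regular value of $f$ on every face of $P$, and
\[
\E[X(P)]\le C(C_0,d)\sum_\sigma\vol_{\dim\sigma}(\sigma),
\]
the sum being over the faces of positive dimension, including $P$. For fixed $P$ and $C_0$, the variables $X(P)$ associated with all such fields are uniformly integrable.
\end{lemma}

\begin{proof}
Choose a linear function $l$ that is nonconstant on every edge. For a face $\sigma$ of dimension $k\ge1$, let $e_2,\dots,e_k$ be an orthonormal basis of the vectors parallel to $\sigma$ and annihilated by $l$. Put $G=(f,\partial_{e_2}f,\dots,\partial_{e_k}f):\sigma\to\R^k$.

Since $f(x)$ is independent of $\nabla f(x)$, the vectors $(f(x),\nabla_\sigma f(x))$ and $G(x)$ have uniformly bounded densities. By Bulinskaya's lemma \cite[Chapter 6]{AW}, a.s.\ the first has no zeros on $\sigma$, and the second has none on $\partial\sigma$. The zeros of $G$ are the critical points of $l$ on $f^{-1}(0)\cap\sigma$. Let $N_\sigma$ be their number, and put
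\[
I=\liminf_{\eps\to0}\eps^{-k}\vol_k\{x\in\sigma:|G(x)|\le\eps\}.
\]
Fatou's lemma gives $\E[I]\le C\vol_k(\sigma)$. Linearising $G$ at its zeros gives $I\ge c\sum_{G(x)=0}|\det DG(x)|^{-1}$. Hence a.s.\ all the zeros are nondegenerate. By Fatou's lemma again, and Gaussian regression,
\[
\E[N_\sigma]\le C\liminf_{\eps\to0}\eps^{-k}\int_\sigma\E\big[|\det DG(x)|;\,|G(x)|\le\eps\big]dx\le C\vol_k(\sigma).
\]
At most $C\tau I$ zeros have $|\det DG|\le\tau$. By the inverse function theorem, the number of the other zeros is bounded by a polynomial in $\tau^{-1}$ and $\|f\|_{C^{2,1/2}(P)}$. As $\tau>0$ is arbitrary, $N_\sigma$ is uniformly integrable.

We have shown that $l$ is a Morse function on the manifold with corners $f^{-1}(0)\cap P$: its critical points on each stratum are nondegenerate, and are not critical for any larger stratum. Passing such a point attaches at most one cell, up to homotopy \cite{GM}. (The conditions are $C^2$-open, so $f$ may be smoothed first.) Thus $X(P)\le\sum_\sigma N_\sigma$.
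\end{proof}

\begin{lemma}[Cutting]\label{lem:cut}
Let $Y$ be a finite union of cells $Q$, diffeomorphic to $d$-dimensional polytopes and meeting along faces. If $0$ is a regular value of $f$ on every face, then
\[
\Big|b_i(f^{-1}(0)\cap Y)-\sum_QX_i(Q)\Big|\le2\sum_Q\sum_{\sigma<Q}X(\sigma),
\]
where $\sigma<Q$ ranges over the proper faces. Also $|X_i(Q)-X_{d-1-i}(Q)|\le\sum_{\sigma<Q}X(\sigma)$.
\end{lemma}

\begin{proof}
Let $Z=f^{-1}(0)$. We use cohomology with compact supports. By its long exact sequence, deleting a closed subset $V$ from a locally compact space changes each $\dim H^i_c$ by at most $\dim H_c^*(V)$. Each $Z\cap\sigma$ is a compact orientable manifold with boundary, so Lefschetz duality gives $\dim H_c^*(Z\cap\sigma^\circ)=X(\sigma)$, where $\sigma^\circ$ is the open face.

Delete the sets $Z\cap\sigma^\circ$ with $\dim\sigma<d$, in order of increasing dimension, both from $Z\cap Y$ and from the disjoint union of the $Z\cap Q$. The two results are the same space, which proves the first inequality. For the second, do this to a single $Z\cap Q$, and note that $\dim H^i_c(Z\cap Q^\circ)=X_{d-1-i}(Q)$.
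\end{proof}

Let $P$ be a parallelepiped, let $r,R\ge1$, and let $f$ be $C_0$-regular on $RP$. Cut $RP$ by a translate of the cubic grid of side $r$. For almost every translate all the pieces are simple polytopes, and all but $O_{P,r}(R^{d-1})$ of them are full cubes. We apply the two lemmas and average over the translate, obtaining
\begin{equation}\label{eq:add}
\E\bigg|X_i(RP)-\frac1{r^d}\int_{\{y:\,y+Q_r\subseteq RP\}}X_i(y+Q_r)\,dy\bigg|\le\frac{C\vol(RP)}{r}+O_{P,r}(R^{d-1}),
\end{equation}
where $C$ depends only on $C_0$ and $d$.

\begin{lemma}\label{lem:cubes}
Let $f=F$ satisfy $(\rho2)$ and $(\rho3)$. There is a number $\hc_i(F)$ such that $r^{-d}\E[X_i(Q_r)]=\hc_i(F)+O(1/r)$, and $\hc_i(F\circ M)=|\det M|\,\hc_i(F)$ for every invertible linear map $M$. Under $(\rho1)$, $r^{-d}X_i(Q_r)\to\hc_i(F)$ in mean.
\end{lemma}

\begin{proof}
By \eqref{eq:add} and stationarity, for every $P$ and $r$, all the limit points of $\E[X_i(RP)]/\vol(RP)$ as $R\to\infty$ lie within $C/r$ of $r^{-d}\E[X_i(Q_r)]$. So there is a single limit point $\hc_i(F)$, it does not depend on $P$, and the error term is as stated. Taking $P=MQ_1$ gives the transformation rule.

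Under $(\rho1)$ the translations act ergodically, by the Fomin-Grenander-Maruyama theorem (see \cite{NS}). Divide \eqref{eq:add} by $R^d$, let $R\to\infty$ using the mean ergodic theorem, and then let $r\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global} and Theorem \ref{thm:Euclid}a--c}

\begin{proof}
Take a smooth triangulation of $\M$. Split each simplex into the $d+1$ cubes on which one of the barycentric coordinates is maximal. Each cube is $\pi(Q_1)$, for a diffeomorphism $\pi$ defined near $Q_1$. For large $L$ the field $f(y)=f_L(\pi(y/L))$ is $C_0$-regular on $Q_L$, with $C_0$ independent of $L$. By Lemmas \ref{lem:Morse} and \ref{lem:cut}, $b_i(f_L^{-1}(0))$ differs from the sum of $X_i(Q_L)$ over the cubes by $O(L^{d-1})$ in mean. It is thus enough to treat one cube.

Fix $r\ge1$. For almost every $u\in Q_1$, the covariance of $f(Lu+\cdot)$ converges to that of $F^u=F_{\pi(u)}\circ D\pi(u)$. These fields are tight in $C^1(Q_r)$, so they converge in law there. The functional $X_i(Q_r)$ is locally constant in $C^1$ near any function having $0$ as a regular value on all the faces. Hence $r^{-d}X_i(Lu+Q_r)$ converges in law to
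\[
Y_r(u)=r^{-d}\,b_i\big((F^u)^{-1}(0)\cap Q_r\big).
\]
By Lemma \ref{lem:Morse} these variables are uniformly integrable, and their means are bounded uniformly in $u$, $L$ and $r$. Now \eqref{eq:add} and dominated convergence give
\begin{align*}
\limsup_{L\to\infty}\Big|\frac{\E[X_i(Q_L)]}{L^d}-\int_{Q_1}\hc_i(F^u)\,du\Big|&\le\frac Cr+\int_{Q_1}\big|\E[Y_r(u)]-\hc_i(F^u)\big|\,du,\\
\limsup_{L\to\infty}\E\Big|\frac{X_i(Q_L)}{L^d}-\int_{Q_1}\hc_i(F^u)\,du\Big|&\le\frac Cr+\int_{Q_1}\E\big|Y_r(u)-\hc_i(F^u)\big|\,du .
\end{align*}
By Lemma \ref{lem:cubes}, the first right-hand side tends to $0$ as $r\to\infty$, and so does the second under $(\rho1)$. The same lemma gives $\int_{Q_1}\hc_i(F^u)du=\int_{\pi(Q_1)}\hc_i(F_x)dx$. This proves Theorem \ref{thm:global}.

The argument applies unchanged to the closed unit ball of $\R^d$ and the fields $F(L\,\cdot)$. Together with Lemma \ref{lem:cubes}, this gives parts a and b of Theorem \ref{thm:Euclid}. The second inequality of Lemma \ref{lem:cut} gives $\hc_i=\hc_{d-1-i}$. A connected manifold with nonempty boundary has no top homology, so $\hb_{d-1}(R)=\beta_{d-1}(R)=\beta_0(R)$ a.s. Part c follows.
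\end{proof}

The Kostlan ensemble on the sphere is admissible, with $L=\sqrt n$ and the Bargmann-Fock limit \cite{So}. On $\R\mathrm P^d$ we run the same proof, lifting each cube to the sphere. Thus Corollary \ref{cor:Kostlan} will follow once Theorem \ref{thm:Euclid}d is proved.

\section{Proof of Theorem \ref{thm:perc}}\label{sec:perc}

From now on $d\ge3$ and $F$ satisfies (I). We prove the following slightly more precise statement.

\begin{proposition}\label{prop:sector}
For every $t_0>0$ there is $\delta>0$ such that, for every open sector $V\subseteq\R^2$, a.s.\ the set $\{F>\delta\}\cap(V\times[0,t_0])$ contains a path tending to infinity.
\end{proposition}

\subsection{Auxiliary lemmas}

Write $y=(x,z)\in\R^2\times\R^{d-2}$ and $\br x=(1+|x|^2)^{1/2}$. Put
\[
\partial=\partial/\partial z_1,\qquad f_n(x)=\partial^nF(x,0).
\]
The Cameron-Martin space $H$ of $F$ consists of the real functions $v(y)=\int e^{\ii\lambda\cdot y}\hat v(\lambda)\,d\rho(\lambda)$, with $\|v\|=\|\hat v\|_{L^2(\rho)}$. For $v\in H$, let $\br{F,v}$ be the linear functional of $F$ with $\E[\br{F,v}F(y)]=v(y)$. Its variance is $\|v\|^2$. For $j\in\Z^2$, a subscript $j$ on $v$, or on another auxiliary function, denotes its translate by $j$ in the variable $x$.

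The reflection $z\mapsto-z$ splits $H$ into even and odd subspaces $H^e\oplus H^o$, and splits $F$ into independent even and odd parts. The fields $f_0,f_2$ depend only on the even part, and $f_1$ only on the odd part.

We use three standard facts, see \cite{Bo,Ch,Ja}.
\begin{itemize}
\item[(G1)] \emph{Cameron-Martin formula.} For $v\in H$ and $\Psi\ge0$, $\E[\Psi(F+v)]=\E[\Psi(F)e^{\br{F,v}-\|v\|^2/2}]$.
\item[(G2)] \emph{Concentration.} If $N$ is a continuous seminorm with $N(v)\le\sigma\|v\|$ on $H$, then $\prob\{N(F)>\E N(F)+\sigma u\}\le e^{-u^2/2}$. In particular, take a stationary field whose derivatives of order at most $2$ have variance at most $\sigma^2$. The supremum of its modulus over $[0,R]^2$, or over $[0,R]^2\times[0,1]$, has all its $L^p$ norms $O_p(\sigma\sqrt{\log R})$, and is at most $C\sigma\sqrt{\log R}$ with probability $1-o(1)$.
\item[(G3)] \emph{Covariance formula and hypercontractivity.} Let $F^\tau=e^{-\tau}F+\sqrt{1-e^{-2\tau}}F'$, with $F'$ an independent copy of $F$. For square integrable functionals $X,Y$ with square integrable $H$-gradients,
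\[
\Cov(X,Y)=\int_0^\infty e^{-\tau}\,\E\br{\nabla X(F),\nabla Y(F^\tau)}_H\,d\tau .
\]
For any $X,Y\ge0$ we have $\E[X(F)Y(F^\tau)]\le\|X\|_p\|Y\|_p$, where $p=1+e^{-\tau}$.
\end{itemize}

Let $\nu$ be the law of $|\lambda|$ under $\rho$. After a dilation we may assume that $\nu([3,6])>0$. Call a function on $\R^2$ \emph{band-limited} if its Fourier transform is supported in the closed unit disc. Fix a band-limited Schwartz function $\omega\ge0$ with $\omega(0)>0$, and put
\[
\varphi=\omega*\br{\cdot}^{-7}.
\]
Then $\varphi$ is band-limited and $c\br x^{-7}\le\varphi(x)\le C\br x^{-7}$.

\begin{lemma}[Consequences of isotropy]\label{lem:spec}\leavevmode
\begin{enumerate}[a.]
\item The derivatives of $\kappa$ of order at most $2$ are $O(1/|y|)$.
\item If the matrix $M$ is within $\eps\le1/2$ of the identity, then the spectral densities of $f_0$ and $f_0\circ M$ differ by $O(\sqrt\eps)$ in $L^1$.
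\item The spectral density of $f_1$ is bounded, is positive near $0$, and has all its moments finite.
\item As $D\to\infty$,
\[
\sup_{\|v\|\le1}\ \sum_{n\in\Z^2,\ |n|_\infty\le2D}\ \sup_{n+[-1,1]^2}|v(\cdot,0)|^2=o(D).
\]
\item Let $\Dc$ consist of those $v\in H$ that, with all their derivatives, decay faster than any power of $|x|$, uniformly in $|z|\le1$. Then $\Dc$ is dense in $H$.
\item There is a bounded linear map $\Ec$ from the band-limited functions in $L^2(\R^2)$ to $H^e$, commuting with translations, with $\Ec p(\cdot,0)=p$. If $p=O(\br x^{-n})$, then each $\partial^l\Ec p$ is $O(\br x^{-n})$ for $|z|\le1$. If $p=O(|x|^4)$ at the origin, then $\Ec p=O(|y|^4)$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier transform of the uniform measure on the unit sphere is $O(1/|y|)$, as are its derivatives. Integrating over the radius gives part a.

Given $|\lambda|=s$, we have $\lambda=(k,\sqrt{s^2-|k|^2}\,\theta)$. Here $\theta$ is uniform on the unit sphere of $\R^{d-2}$, and $k\in\R^2$ is independent of $\theta$, with density $s^{-2}w_*(k/s)$, where
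\[
w_*(k)=c\,(1-|k|^2)^{(d-4)/2}\,\mathbf 1_{|k|<1}.
\]
By scale invariance it suffices to check part b for $w_*$. The points within $C\eps$ of the unit circle contribute $O(\sqrt\eps)$. At distance $u>C\eps$ from it the two densities differ by $O(\eps u^{-3/2})$, which also integrates to $O(\sqrt\eps)$. The density in part c is $c\int(1-|k|^2/s^2)_+^{(d-2)/2}d\nu(s)$, and has the stated properties.

By Sobolev's inequality, the sum in part d is at most
\[
C\sum_{|\alpha|\le2}\int|\partial_x^\alpha v(x,0)|^2\,\omega\Big(\frac{x}{CD}\Big)dx\le CD^2\|v\|^2\sup_{k'}\int_{|k-k'|\le1/D}(1+|\lambda|)^4d\rho(\lambda).
\]
To see the inequality, expand the square as a double integral over $\lambda,\lambda'$, in which only $|k-k'|\le1/D$ contributes, and use $2|k^\alpha\hat v(\lambda)k'^\alpha\hat v(\lambda')|\le|k^\alpha\hat v(\lambda')|^2+|k'^\alpha\hat v(\lambda)|^2$. A disc of radius $\eps$ has $w_*$-mass $O(\min(1,\eps^{3/2}))$. So the last bound is at most
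\[
CD\|v\|^2\int(1+s)^4\min\big(D,s^{-3/2}D^{-1/2}\big)\,d\nu(s).
\]
The minimum is at most $1/s$ and tends to $0$. Part d follows by dominated convergence.

For part e, take $\hat v$ smooth and compactly supported away from the plane $\R^2\times\{0\}$. Such $\hat v$ are dense, and integration by parts in $k$ shows that $v\in\Dc$.

For part f, write $p(x)=\int e^{\ii k\cdot x}\hat p(k)dk$, and define $v=\Ec p$ by
\[
\hat v(\lambda)=\frac{\hat p(k)\,s^2\,\mathbf 1_{[3,6]}(s)}{\nu([3,6])\,w_*(k/s)}.
\]
Then $\|v\|\le C\|p\|_{L^2}$, and $v(\cdot,z)$ is obtained from $p$ by the Fourier multiplier
\[
\frac1{\nu([3,6])}\int_{[3,6]}\E_\theta\cos\big(\sqrt{s^2-|k|^2}\,\theta\cdot z\big)\,d\nu(s).
\]
This is smooth for $|k|\le2$. So, after a cutoff, it and its $z$-derivatives act by convolution with Schwartz kernels, which gives the decay. The multiplier is even in $z$ and equals $1$ at $z=0$, where its second $z$-derivatives are quadratic polynomials in $k$. This gives the last assertion.
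\end{proof}

For a family $\Pc$ of paths in a rectangle $W$ and a continuous function $u$, define the \emph{threshold}
\[
T_\Pc(u)=\sup_{\gamma\in\Pc}\min_\gamma u .
\]
We write $T_R$ for the threshold of the left-right crossings of $[0,3R]\times[0,R]$.

It is convenient to smooth the thresholds. If $W$ has size of order $R$, triangulate it with triangles of diameter at most $1/R$. Let $u^\zeta$ be the piecewise affine function with values $u(x)+\zeta_x$ at the vertices $x$, where the $\zeta_x$ are independent with a smooth density supported in $[-1/R,1/R]$. The \emph{smoothed threshold} $\widetilde T_\Pc(u)=\E_\zeta[T_\Pc(u^\zeta)]$ satisfies
\begin{equation}\label{eq:smooth}
|\widetilde T_\Pc(u)-T_\Pc(u)|\le\big(1+\sup_W|\nabla u|\big)/R .
\end{equation}
It is a smooth nondecreasing function of the values of $u$ at the vertices, and commutes with adding constants. Its gradient is therefore a probability measure $\mu(u)$ on the vertices.

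\subsection{Crossings in the plane}

\begin{lemma}\label{lem:RSW}
There are a constant $C_*>0$ and arbitrarily large $R$ such that
\[
\prob\big\{T_R(f_0)\ge-C_*/\sqrt{\log R}\big\}\ge0.999 .
\]
\end{lemma}

\begin{proof}
We consider families $\Pc$ of paths in $[-10s,10s]^2$, with $s\to\infty$ along a sequence, and put $r=\sqrt s$. Call $\Pc$ \emph{possible} if $\prob\{T_\Pc(f_0)\ge-C/\sqrt{\log s}\}$ stays bounded away from $0$ for some $C$. Call it \emph{certain} if the lower limit of this probability tends to $1$ as $C\to\infty$. Both notions are invariant under rigid motions. By the union bound, a family obtained by gluing paths from boundedly many certain families is certain.

\smallskip\noindent\emph{Step 1. If $\Pc$ is possible, then the family $\Pc^+$ of its vertical translates by at most $r$ is certain.} The same then holds for horizontal translates.

Let $\Pc'$ consist of the vertical translates by at most $r/2$. Let $\overline T$ be the average of $\widetilde T_{\Pc'}(f_0(\cdot+(0,n)))$ over the integers $|n|\le r/2$. Up to the negligible error \eqref{eq:smooth},
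\[
T_\Pc(f_0)\le\overline T\le T_{\Pc^+}(f_0).
\]
The gradient of $\overline T$ is a probability measure. Let $m_k$ be its mass on the $k$'th horizontal strip of height $\sqrt r$. Stationarity and the averaging give $\E[m_k]\le C/\sqrt r$. In (G3), pairs of points in nonadjacent strips contribute $O(1/\sqrt r)$, by Lemma \ref{lem:spec}a. Since $0\le m_k\le1$ and $\sum m_k=1$, we get
\begin{align*}
\Var\overline T&\le\frac C{\sqrt r}+3\int_0^\infty e^{-\tau}\sum_k\|m_k\|_{1+e^{-\tau}}^2\,d\tau\\
&\le\frac C{\sqrt r}+3\int_0^\infty e^{-\tau}\Big(\frac C{\sqrt r}\Big)^{\tanh(\tau/2)}d\tau\le\frac C{\log s}.
\end{align*}
As $\Pc$ is possible, Chebyshev's inequality gives $\E[\overline T]\ge-C/\sqrt{\log s}$. A second application of it shows that $\Pc^+$ is certain.

\smallskip\noindent\emph{Step 2. The top-bottom crossings of $W=[0,s]\times[-s/2-4r,s/2+4r]$ are certain.}

If the left-right threshold of $u$ in a square is negative, then the top-bottom threshold of $-u$ is positive. By symmetry, the crossing threshold of $f_0$ in a square is nonnegative with probability at least $1/2$.

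A rectangle of width $s-2r$ and height $s+8r$ is the image of a square under a matrix $M$ within $O(s^{-1/2})$ of the identity. Write $f_0$ and $f_0\circ M$ as a common field, whose spectral density is the minimum of theirs, plus independent remainders. By Lemma \ref{lem:spec}b and Cauchy-Schwarz, the derivatives of order at most $2$ of the remainders have variance $O(s^{-1/8})$. By (G2), the remainders are $o(1/\sqrt{\log s})$ on the square with probability $1-o(1)$. So the top-bottom crossings of this rectangle are possible. Now apply Step 1 with horizontal translates.

\smallskip\noindent\emph{Step 3. Gluing.}
Let $\Pc_s(I)$ consist of the left-right crossings of $[0,s]\times[-s/2,s/2]$ that end at a height in $I$, and put $p_s(I)=\prob\{T_{\Pc_s(I)}(f_0)\ge0\}$. This is subadditive in $I$, and $p_s([0,s/2])\ge1/4$. Let $a(s)$ be the least integer $a\ge0$ with $p_s([0,a+1])\ge1/8$. Then $p_s([a(s),s/2])\ge1/8$. Since $a(s)\le s/2$, there are infinitely many powers of two $s$ with
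\[
a(2s)+1\le4(a(s)+1).
\]
We work along these $s$, and write $a=a(s)$.

Shift $\Pc_s([a,s/2])$ up by $3r$ and apply Step 1. We see that the left-right crossings of $W$ ending at height at least $a+2r$ are certain. Take one path from this family and one from each of its three reflections, and join them by a top-bottom crossing from Step 2. The result is a connected set $\mathsf X\subseteq W$ that meets each vertical side of $W$ both at a height $\ge a+2r$ and at a height $\le-a-2r$.

One of the four quarters $I$ of $[0,a(2s)+1]$ has $p_{2s}(I)\ge1/32$. Translate $\Pc_{2s}(I)$ so that its target segment is centred at $(s,0)$, and apply Step 1. We obtain a certain family of left-right crossings of
\[
[-s,s]\times[y_0-s-r,\,y_0+s+r],\qquad|y_0|\le s+1,
\]
that end at a height of modulus at most $(a+1)/2+r<a+2r$. By planarity, each of them meets $\mathsf X$. So do their reflections in the line $x_1=s/2$. The union joins the lines $x_1=-s$ and $x_1=2s$ within a horizontal strip of height $2.5s+5r+1\le2.6s$.

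Put $R=2.6s$. We have shown that lengthwise crossings of a $3s\times R$ rectangle are certain, and hence so are crossings of an $R\times R$ square. Translates of the rectangle by successive multiples of $0.4s$ overlap in such squares. Gluing boundedly many crossings, we cross $[0,3R]\times[0,R]$.
\end{proof}

\subsection{The size of the field near the pivot}

In this subsection and the next, $R\to\infty$ and
\[
K=\sqrt{\log R},\qquad W=[0,3R]\times[0,R],\qquad T=\widetilde T_R .
\]
The \emph{pivot} of a random function $U$ is a point $S\in W$ whose law, conditionally on $F$, is $\mu(U)$. Let $J\in\Z^2$ be the lattice point nearest to $S$, with ties broken by a fixed rule. It lies in a deterministic set $\Lambda$ of size $O(e^{2K^2})$, so for all $v\in H$,
\begin{equation}\label{eq:max}
\E\Big[\max_{j\in\Lambda}\br{F,v_j}^2\Big]\le CK^2\|v\|^2 .
\end{equation}
The next lemma improves this bound at the pivot.

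\begin{lemma}\label{lem:ring}
Let $U=f_0+af_2+b$, where $a,b$ are continuous functions determined by the odd part of $F$, with $|a|\le1/K$ and $|b|\le1$. For each fixed $v\in H^e$, uniformly in $a$ and $b$,
\[
\E\big[|\br{F,v_J}|;\,|T(U)|\le1\big]=o(K),\qquad\E\big[|f_2(S)|;\,|T(U)|\le1\big]=o(K).
\]
\end{lemma}

\begin{proof}
Sobolev's inequality bounds $|f_2(S)|$ by $C\sum_{|\alpha|\le2}\int_{[-1,1]^2}|\partial_x^\alpha f_2(J+x)|dx$. Each integrand has the form $|\br{F,v_J}|$ with $v\in H^e$. So the second claim follows from the first, \eqref{eq:max} and dominated convergence.

Conditioning on the odd part, we may take $a,b$ deterministic. By \eqref{eq:max} and Lemma \ref{lem:spec}e we may assume that $v\in\Dc\cap H^e$ and $\|v\|=1$. By \eqref{eq:max} again, and since $v$ can be replaced by $-v$, it suffices to prove that for every $\eps\in(0,1)$,
\begin{equation}\label{eq:goal}
\prob\big\{\br{F,v_J}>\eps K,\ |T(U)|\le1\big\}\to0 .
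\end{equation}
Write $U=U[F]$. Adding $w\in H^e$ to $F$ adds $\Lc w=w(\cdot,0)+a\,\partial^2w(\cdot,0)$ to $U$. By Lemma \ref{lem:spec}f, for large $R$,
\begin{equation}\label{eq:pos}
\tfrac12\varphi_j\le\Lc\Ec\varphi_j\le2\varphi_j\qquad\text{for all }j\in\Z^2 .
\end{equation}

\smallskip\noindent\emph{Step 1. Every point is surrounded by a ring that is cheap to open or close.}
Let $\eta>0$ be small, depending on $\eps$. Choose an integer $D\ge\eta^{-2}$ so large that the supremum in Lemma \ref{lem:spec}d is at most $\eta^2D/16$, and
\begin{equation}\label{eq:tail}
|v(x,0)|+|\partial^2v(x,0)|\le\eta\varphi(x)/2\qquad\text{for }|x|_\infty\ge D-1 .
\end{equation}
Let $M_j$ be the supremum of $|f_0|$ on $j+[-1,1]^2$. By (G2) with $u=3K$, with probability $1-o(1)$ all $j\in\Lambda$ satisfy
\[
\Big(\sum_{|n|_\infty\le2D}M_{j+n}^2\Big)^{1/2}\le CD+\tfrac34\eta\sqrt D\,K\le\eta\sqrt D\,K .
\]
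For each $j$ there is then an integer $D'\in[D,2D]$ with $\sum_{|n|_\infty=D'}M_{j+n}^2\le\eta^2K^2$. We take the least one. For $|n|_\infty=D'$, let $\vartheta_n$ be the least multiple of $1/D$ that is at least $M_{j+n}/K+1/D$. There are at most $16D$ such $n$, so $(\sum\vartheta_n^2)^{1/2}\le9\eta$. Fix $C_1$ with $C_1\varphi\ge2$ on $[-1,1]^2$, and define the \emph{shield} at $j$ to be
\[
w=\Ec\Big(\eta\varphi+C_1\sum_{|n|_\infty=D'}\vartheta_n\varphi_n\Big).
\]
Then $\|w\|\le C\eta$ with $C$ independent of $D$, and we choose $\eta$ so that
\[
\|w\|\le\eps^2/32 .
\]
All shields belong to a finite set $\mathcal W$ that does not depend on $R$. So with probability $1-o(1)$ we also have $|\br{F,w_j}|\le3K\|w\|$ for all $j\in\Lambda$ and $w\in\mathcal W$, as well as $|af_2+b|\le C$ on $W$. Let $\mathcal G$ be the event that all the bounds of this step hold.

\smallskip\noindent\emph{Step 2. The ring screens its interior.}
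Suppose that $\mathcal G$ holds and $|T(U)|\le1$. Let $w$ be the shield at $j$, and put
\[
U^\pm=U[F-\eps Kv_j\pm Kw_j].
\]
We claim that, for large $R$,
\begin{equation}\label{eq:screen}
T(U^-)\le T(U)\le T(U^+).
\end{equation}
By \eqref{eq:pos} and \eqref{eq:tail}, we have $U^-\le U\le U^+$ wherever $|x-j|_\infty\ge D'-1$. By the choice of $\vartheta_n$, at the points of $W$ with $\big||x-j|_\infty-D'\big|\le1$ we have $\pm U^\pm\ge K/D-C\ge10$.

Let $Q=\{|x-j|_\infty\le D'\}$. The set $\partial Q\cap W$ is connected, and touches each side of $W$ that $Q$ touches. Fix the noise $\zeta$ in the definition of $T$, and note that $|T_R(U^\zeta)|\le2$. Any crossing can be rerouted along $\partial Q\cap W$ so as to avoid the interior of $Q$. Hence $T_R((U^+)^\zeta)\ge T_R(U^\zeta)$. A crossing on which $(U^-)^\zeta\ge-2$ avoids $\partial Q$, and therefore avoids $Q$. Hence $T_R((U^-)^\zeta)\le T_R(U^\zeta)$. Averaging over $\zeta$ gives \eqref{eq:screen}.

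\smallskip\noindent\emph{Step 3. A change of variables that preserves the threshold.}
Fix $j\in\Lambda$ and $w\in\mathcal W$. Let $E$ be the event that $\mathcal G$ holds, $|T(U)|\le1$, the shield at $j$ is $w$, and $\br{F,v_j}>\eps K$. Put
\[
G(F)=\int\Lc w_j\,d\mu(U[F]),
\]
which is the derivative of $T(U[F])$ in the direction $w_j$.

Write $F=F^\perp+uw_j$, where $u=\br{F,w_j}/\|w\|^2$ is independent of $F^\perp$ and has density $\phi(u)$ proportional to $e^{-u^2\|w\|^2/2}$. Given $F^\perp$, the functions
\[
\tau_1(u)=T(U[F^\perp+uw_j]),\qquad\tau_2(u)=T(U[F^\perp+uw_j-\eps Kv_j])
\]
are increasing diffeomorphisms of $\R$, by \eqref{eq:pos}. Define $\tilde u$ by $\tau_2(\tilde u)=\tau_1(u)$, so that $\tau_1'(u)\,du=\tau_2'(\tilde u)\,d\tilde u$. On $E$ we have $|u|\le3K/\|w\|$, and $|\tilde u-u|\le K$ by \eqref{eq:screen}. Consequently
\[
\frac{\phi(u)}{\phi(\tilde u)}\le e^{4\|w\|K^2}\le e^{\eps^2K^2/8},\qquad\br{F^\perp+\tilde uw_j,v_j}\ge\eps K-\|w\|K\ge\tfrac34\eps K .
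\]
We change the variable from $u$ to $\tilde u$, and then apply (G1):
\begin{align*}
\E[G(F);E]&\le e^{\eps^2K^2/8}\,\E\big[G(F-\eps Kv_j);\,\br{F,v_j}\ge\tfrac34\eps K\big]\\
&=e^{\eps^2K^2/8}\,\E\big[G(F)e^{-\eps K\br{F,v_j}-\eps^2K^2/2};\,\br{F,v_j}\ge-\tfrac14\eps K\big]\\
&\le e^{-\eps^2K^2/8}\,\E[G(F)].
\end{align*}
By \eqref{eq:pos}, $G(F)\ge c\eta\,\prob\{J=j\mid F\}$, and the sum of $G(F)$ over all $j$ and $w$ is bounded independently of $R$. Summing the last display, we see that the probability in \eqref{eq:goal} is at most $\prob(\mathcal G^c)+O(e^{-\eps^2K^2/8})$.
\end{proof}

\subsection{Bending the plane}

We first construct the band-limited minorant. Put
\[
\psi(x)=c_0\big(1-|x|^2/D_0^2\big)\,\omega(x),
\]
with $D_0$ so large that $\int\psi>0$, and $c_0>0$ so small that $\sum_j|\psi_j|\le1$ everywhere. Then $\psi$ is band-limited, and $\psi(x)\le0$ for $|x|\ge D_0$. By Poisson summation, $\sum_j\psi_j\equiv\int\psi$. Define
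\[
\Theta(u)=\min\Big\{1,\Big(\min_{|x|\le D_0}u(x)-1\Big)_+\Big\},\qquad\xi=\xi[f_1]=\sum_{j\in\Z^2}\Theta\big(f_1(j+\cdot)\big)\,\psi_j .
\]
If $f_1(x)<1$, then the terms with $|x-j|\le D_0$ vanish, and the others are nonpositive at $x$. Hence
\begin{equation}\label{eq:minor}
-1\le\xi\le\mathbf 1_{\{f_1\ge1\}} .
\end{equation}
By Lemma \ref{lem:spec}c the spectral support of $f_1$ has interior points, so the law of $f_1$ has full support in the continuous functions on any disc. Therefore
\[
m:=\E[\Theta(f_1)]\int\psi>0 .
\]
The next lemma says that the pivot cannot avoid the places where $\xi$ is positive.

\begin{lemma}\label{lem:typical}
Fix $A>0$. Let $U=f_0+s\xi$ with $0\le s\le A/K$. Let $Y$ be a function of $U$ with values in $[0,1]$ that vanishes unless $|T(U)|\le1$. Then $\E[Y(\xi(S)-m)]\to0$, uniformly in $s$ and $Y$.
\end{lemma}

\begin{proof}
Let $l(f_1)$ be a finite linear combination of values of $f_1$ and of its derivatives. Then $l(f_1)=\br{F,v}$ for some $v\in H^o$. Adding $v_j$ to $F$ leaves $f_0$ unchanged and adds $\dot v_j$ to $f_1$, where $\dot v(x)=\E[f_1(x)l(f_1)]$. By Lemma \ref{lem:spec}c, $\dot v$ and all its derivatives are in $L^2(\R^2)$. So the numbers $e_n=\sup_{|x-n|\le D_0}|\dot v(x)|$ are square summable over $n\in\Z^2$. Since $\Theta$ is $1$-Lipschitz,
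\[
\xi[f_1+\dot v_j]-\xi[f_1]=\sum_n\delta_{j,n}\psi_{j+n},\qquad|\delta_{j,n}|\le e_n .
\]
Let $\Delta^j=\sum_n\delta_{j,n}\Ec\psi_{j+n}\in H^e$. It is determined by the odd part of $F$, and $\|\Delta^j\|^2\le C\sum e_n^2$.

Let $\Psi\ge0$ be a function of $U$. We apply (G1) in the direction $v_j$, and then, conditionally on the odd part, in the direction $s\Delta^j$:
\[
\E\big[\Psi(U)e^{\br{F,v_j}-\|v\|^2/2}\big]=\E\big[\Psi(f_0+s\xi[f_1+\dot v_j])\big]=\E\big[\Psi(U)e^{s\br{F,\Delta^j}-s^2\|\Delta^j\|^2/2}\big].
\]
Let $Y'$ be a function of $(U,S)$ with values in $[0,1]$. The conditional law of $S$ depends only on $U$, so we may take $\Psi=\E[Y'\mathbf 1_{J=j}\mid F]$. Summing over $j$ gives
\begin{equation}\label{eq:Laplace}
\E\big[Y'e^{l(f_1(J+\cdot))}\big]=\E\big[e^{l(f_1)}\big]\cdot\E\big[Y'e^{s\br{F,\Delta^J}-s^2\|\Delta^J\|^2/2}\big].
\end{equation}

The last exponential is bounded in $L^2$. Indeed, by Jensen's inequality,
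\begin{equation}\label{eq:L2}
\E\big[e^{2s\br{F,\Delta^J}}\big]\le\Big(\sum_{j\in\Lambda}\E\big[e^{K\br{F,\Delta^j}}\big]\Big)^{2s/K}\le\big(Ce^{CK^2}\big)^{2A/K^2}\le C .
\end{equation}
It also tends to $1$ in probability on the event $|T(U)|\le1$. To see this, split the sum defining $\Delta^J$ at $|n|=N$. By Lemma \ref{lem:ring}, on this event the terms with $|n|\le N$ contribute $o(K)$ to $\br{F,\Delta^J}$, in mean. For each $j$, the remaining part of $\br{F,\Delta^j}$ is conditionally Gaussian, with variance at most $C\sum_{|n|>N}e_n^2$. Its maximal modulus over $j\in\Lambda$ thus has mean at most $CK(\sum_{|n|>N}e_n^2)^{1/2}$. It remains to recall that $s\le A/K$ and to let $N\to\infty$.

Now suppose that $Y'$ vanishes unless $|T(U)|\le1$, and consider any sequence of choices along which $\E[Y']$ is bounded away from $0$. Under the probability measures $Y'd\prob/\E[Y']$, the finite-dimensional Laplace transforms of $f_1(J+\cdot)$ converge to those of $f_1$, by \eqref{eq:Laplace}. These laws are also tight for locally uniform convergence. Indeed, \eqref{eq:Laplace} and \eqref{eq:L2}, with weight $1$ and $l(f_1)=\pm\partial_x^\alpha f_1(x)$, bound $\E[|\partial_x^\alpha f_1(J+x)|^2]$ uniformly in $x$ and $|\alpha|\le2$. So $f_1(J+\cdot)$ converges in law to $f_1$. Hence, for every $n\in\Z^2$,
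\[
\E\big[Y'\,\Theta(f_1(J+n+\cdot))\big]=\E[Y']\,\E[\Theta(f_1)]+o(1).
\]
This is trivially true when $\E[Y']\to0$, so it holds uniformly in $s$ and $Y'$. Apply it to the positive and negative parts of $Y\psi(S-J-n)$. Since $\psi$ decays rapidly we may sum over $n$, and $\sum_n\psi_n\equiv\int\psi$ gives $\E[Y\xi(S)]=m\,\E[Y]+o(1)$.
\end{proof}

Fix a smooth $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. With $C_*$ as in Lemma \ref{lem:RSW}, put
\[
A=\frac{C_*+5}m,\qquad t=\frac AK,\qquad h(x)=t\chi(f_1(x)),\qquad g(x)=F(x,h(x),0,\dots,0).
\]
Thus $g$ is the restriction of $F$ to the graph of $h$, a surface in $\R^2\times[0,t]$. Its law is invariant under the rigid motions of the plane.

\begin{lemma}\label{lem:seed}
There are arbitrarily large $R$ for which $\prob\{T_R(g)\ge1/K\}\ge0.99$.
\end{lemma}

\begin{proof}
Take $R$ from Lemma \ref{lem:RSW}. Let $\Phi$ be smooth, equal to $0$ on $(-\infty,-C_*-3]$ and to $1$ on $[-C_*-1,\infty)$, with $0\le\Phi'\le1$. By \eqref{eq:smooth}, $\E[\Phi(KT(f_0))]\ge0.999-o(1)$.

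We deform $f_0$ in two stages. In both, for large $R$, the factor $\Phi'$ vanishes unless $|T|\le1$. For $0\le s\le t$, Lemma \ref{lem:typical} gives
\[
\frac d{ds}\E\big[\Phi\big(KT(f_0+s\xi)-Ksm\big)\big]=K\,\E\big[\Phi'(\cdots)(\xi(S)-m)\big]=o(K).
\]
For $0\le s\le1$, Lemma \ref{lem:ring} gives
\[
\Big|\frac d{ds}\E\big[\Phi\big(KT(f_0+t\xi+\tfrac s2h^2f_2)-Am\big)\big]\Big|\le\frac{A^2}{2K}\,\E\big[\Phi'(\cdots)|f_2(S)|\big]=o(1).
\]
Integrating both estimates, we get $\E[\Phi(KT(U)-Am)]\ge0.999-o(1)$ for $U=f_0+t\xi+\frac12h^2f_2$. So $KT(U)\ge Am-C_*-3=2$ with probability at least $0.999-o(1)$.

By \eqref{eq:minor}, $hf_1\ge t\xi$. By Taylor's formula and (G2), with probability $1-o(1)$,
\[
g\ge f_0+hf_1+\tfrac12h^2f_2-Ct^3K\ge U-O(K^{-2})\qquad\text{on }W .
\]
The lemma now follows from the monotonicity of $T$ and \eqref{eq:smooth}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sector} and Theorem \ref{thm:perc}}

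\begin{proof}
We use a standard renormalisation. The decoupling follows Muirhead's idea \cite{Mu} of bounding covariances of thresholds. Fix a large $R$ from Lemma \ref{lem:seed}, with $t\le\min(t_0,1)$. This also fixes $g$, and the constants below do not depend on $t$. Put
\[
R_n=3^nR,\quad\delta_n=R_n^{-1/4},\quad\ell_0=1/K,\quad\ell_{n+1}=\ell_n-3\delta_n,\quad q_n=\prob\{T_{R_n}(g)<\ell_n\}.
\]
Then $q_0\le0.01$, and $\ell_n\ge1/(2K)$ for all $n$ if $R$ is large.

A $9R_n\times3R_n$ rectangle contains two $9R_n\times R_n$ strips at distance $R_n$. A crossing of a strip can be glued from lengthwise crossings of four $3R_n\times R_n$ rectangles and transversal crossings of three squares. So if $T_{R_{n+1}}(g)<\ell_{n+1}$, then in each strip one of these seven thresholds is below $\ell_{n+1}$. Each of the fourteen thresholds is below $\ell_n$ with probability at most $q_n$.

Take one threshold from each strip, and let $T',T''$ be their smoothed versions. By \eqref{eq:smooth} and (G2), the smoothing errors exceed $\delta_n$ with probability $O(1/R_n)$. Let $\Psi:\R\to[0,1]$ be smooth, equal to $1$ below $\ell_n-2\delta_n$ and to $0$ above $\ell_n-\delta_n$, with $|\Psi'|\le2/\delta_n$. With $y=(x,h(x),0,\dots,0)$, the derivative of $g(x)$ in a direction $v\in H$ is
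\[
v(y)+t\chi'(f_1(x))\,\partial F(y)\,\partial v(x,0).
\]
The inner products in (G3) therefore involve only derivatives of $\kappa$ of order at most $2$, at points of norm at least $R_n$. By Lemma \ref{lem:spec}a and (G2),
\[
\big|\Cov(\Psi(T'),\Psi(T''))\big|\le\frac C{\delta_n^2R_n}\,\E\big[(1+\sup|\partial F|)^2\big]\le\frac{C\log R_n}{\sqrt{R_n}},
\]
the supremum being over the product of the rectangle with $[0,1]$. Summing over the $49$ pairs, we obtain for large $R$
\[
q_{n+1}\le49q_n^2+R_n^{-1/3}.
\]
By induction $q_n\le0.01$ and $q_{n+1}\le q_n/2+R_n^{-1/3}$. Hence $\sum q_n<\infty$.

We may assume that the sector $V$ has its apex at $0$ and contains the positive $x_1$-axis. For a large constant $N$, it contains all the rectangles
\[
[NR_n,(N+1)R_{n+1}]\times[0,R_n]\qquad\text{and}\qquad[NR_n,(N+1)R_n]\times[0,3R_n].
\]
Put $\delta=1/(4K)$. By gluing, with probability $1-O_N(q_n)$ the set $\{g>\delta\}$ contains a horizontal crossing of the first rectangle and a vertical crossing of the second. By Borel-Cantelli, a.s.\ this holds for all large $n$. These crossings join into a path tending to infinity. Its lift to the graph of $h$ proves Proposition \ref{prop:sector}.

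Applying the proposition to $F$ and to $-F$ gives the first assertion of Theorem \ref{thm:perc}. Let $|\ell|\le\delta$. A.s.\ $\ell$ is a regular value of $F$ on $\R^3$. Join the two unbounded sets by a path in $\R^3$ transversal to $\{F=\ell\}$. It crosses this level set an odd number of times, and so it crosses some component an odd number of times. If that component were compact, then by the Jordan-Brouwer theorem it would enclose one of the two unbounded sets. This is impossible.
\end{proof}

\section{Proof of Theorem \ref{thm:Euclid}d}

Fix $1\le i\le d-2$. We keep the notation of \S\ref{sec:perc}, and write $y=(y_1,\dots,y_d)$, so that $x=(y_1,y_2)$.

\begin{lemma}[Linked spheres]\label{lem:link}
There are disjoint embedded spheres $\Sigma_+,\Sigma_-\subseteq\R^d$, of dimensions $i$ and $d-1-i$ and with linking number $\pm1$, such that the following event $\mathcal A$ has positive probability: $\Sigma_+$ lies in an unbounded component of $\{F>0\}$, and $\Sigma_-$ lies in an unbounded component of $\{F<0\}$.
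\end{lemma}

\begin{proof}
Let $\gamma_+$ and $\gamma_-$ be the open positive half-axes of $y_1$ and $y_2$. Let $V_\pm\subseteq\R^2$ be the sectors of half-angle $\pi/8$ around them, and put
\[
\Pi_\pm=\{x\in V_\pm:|x|\ge1\}\times[0,t_0],\qquad P=\Ec\big((y_1^4-y_2^4)\varphi\big).
\]
By Lemma \ref{lem:spec}f, we have $\pm P>0$ on $\gamma_\pm$, and $P=O(|y|^4)$ at the origin. Also $\partial P=O(\br x^{-3})$. So we may fix $t_0$ so small that $\pm P\ge c\br x^{-3}$ on $\Pi_\pm$.

Choose a quadratic form $q(y)=\sum_{l<d}a_ly_l^2$ with $\sum a_l=0$ and $a_1>0>a_2$, having exactly $i$ positive and $d-1-i$ negative coefficients. For a homogeneous harmonic polynomial $p$ of degree $n$, the Funk-Hecke formula gives
\[
\ii^{-n}\int e^{\ii\lambda\cdot y}p(\lambda)\,d\rho(\lambda)=c\,p(y)+O(|y|^{n+2}),\qquad c>0 .
\]
The $3$-jet at the origin is a continuous linear map of finite rank on $H$, so it has the same range on the dense subspace $\Dc$. Hence there are $v,w\in\Dc$ with
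\[
v=q(y)+y_d^3-3y_dy_1^2+O(|y|^4),\qquad w=y_d+O(|y|^3).
\]
Put $u=P+\eps(v-\eta^4w)\in H$. For a small fixed $\eps>0$ and all $\eta\in(0,1]$,
\begin{equation}\label{eq:tent}
\pm u>0\quad\text{on }\gamma_\pm\cup\Pi_\pm .
\end{equation}
Indeed, on an initial segment of $\gamma_\pm$, independent of $\eta$, both $P$ and $v-\eta^4w$ have the required sign. On the rest of $\gamma_\pm\cup\Pi_\pm$ the term $P$ dominates.

Substitute $y_l=\eta^3Y_l$ for $l<d$, and $y_d=\eta^2Y_d$. As $\eta\to0$, locally uniformly in $Y$,
\[
\eps^{-1}\eta^{-6}u\to q(Y)+Y_d^3-Y_d .
\]
Let $E_\pm$ be the span of the $d$'th coordinate axis and the axes with $\pm a_l>0$. Let $\Sigma_\pm$ be the boundaries, in $E_\pm$, of the solid cylinders
\[
\{Y\in E_+:\ q(Y)\le1,\ -\tfrac12\le Y_d\le2\},\qquad\{Y\in E_-:\ q(Y)\ge-1,\ -2\le Y_d\le\tfrac12\}.
\]
The limit function is positive on $\Sigma_+$ and negative on $\Sigma_-$. The sphere $\Sigma_-$ meets the first solid cylinder in the single point $(0,\dots,0,\frac12)$, and does so transversally. So the linking number is $\pm1$. Also, $\Sigma_\pm$ is connected and meets $\gamma_\pm$. We fix $\eta$ so small that $\pm u>0$ on $\Sigma_\pm$, and return to the coordinates $y$.

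By Proposition \ref{prop:sector}, a.s.\ $\Pi_\pm$ contains a path to infinity on which $\pm F>0$. By \eqref{eq:tent}, $\pm(F+Nu)>0$ on this path for every $N\ge0$. Join it to $\Sigma_\pm$ by a compact path in $\gamma_\pm\cup\Pi_\pm$. On the union of this compact path and $\Sigma_\pm$ we have $\pm(F+Nu)>0$ once $N$ is large. So $\prob\{F+Nu\in\mathcal A\}>0$ for some $N$, and (G1) gives $\prob(\mathcal A)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Euclid}d]
Pack into $B(R)$ at least $cR^d$ disjoint translates of a fixed ball containing $\Sigma_+\cup\Sigma_-$. Let $N$ be the number of them for which the corresponding translate of $\mathcal A$ occurs, and denote their spheres by $\Sigma_\pm^1,\dots,\Sigma_\pm^N$.

Let $Z'$ be the union of the components of $\Zc_F\cap\overline{B(R)}$ that meet $\partial B(R)$. Then $\hb_i(R)=\beta_i(R)+b_i(Z')$. For each nodal component contained in $B(R)$ in turn, reverse the sign of $F$ in the bounded region that it encloses. The resulting function changes sign across $Z'$ and nowhere else in the ball. So the closures $Y_\pm$ of its positive and negative sets in the ball satisfy
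\[
Y_+\cup Y_-=\overline{B(R)},\qquad Y_+\cap Y_-=Z' .
\]
Since $H_i(\overline{B(R)})=0$, the Mayer-Vietoris sequence gives $b_i(Z')\ge b_i(Y_+)$.

The unbounded nodal domains have kept their signs. Hence each $\Sigma^k_+$ lies in $Y_+$, and each $\Sigma_-^l$ is disjoint from $Y_+$. The linking number with $\Sigma^l_-$ is thus a linear functional on $H_i(Y_+)$. Its value on $\Sigma_+^k$ is $\pm1$ if $k=l$, and $0$ otherwise. It follows that $b_i(Y_+)\ge N$, and so
\[
\E[\hb_i(R)]-\E[\beta_i(R)]\ge\E[N]\ge c\,\prob(\mathcal A)R^d .
\]
Dividing by $\vol B(R)$ and letting $R\to\infty$ gives $\hc_i>c_i$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991).

\bibitem{AW} J.-M. Aza\"is and M. Wschebor. \emph{Level sets and extrema of random processes and fields}. Wiley, 2009.

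\bibitem{Bo} V. I. Bogachev. \emph{Gaussian measures}. Amer. Math. Soc., 1998.

\bibitem{BR} B. Bollob\'as and O. Riordan. The critical probability for random Voronoi percolation in the plane is $1/2$. \emph{Probab. Theory Related Fields} 136 (2006).

\bibitem{Ch} S. Chatterjee. \emph{Superconcentration and related topics}. Springer, 2014.

\bibitem{DRRV} H. Duminil-Copin, A. Rivera, P.-F. Rodriguez and H. Vanneuville. Existence of an unbounded nodal hypersurface for smooth Gaussian fields in dimension $d\ge3$. \emph{Ann. Probab.} 51 (2023), 228--276.

\bibitem{GW1} D. Gayet and J.-Y. Welschinger. Lower estimates for the expected Betti numbers of random real hypersurfaces. \emph{J. Lond. Math. Soc.} 90 (2014).

\bibitem{GW2} D. Gayet and J.-Y. Welschinger. Betti numbers of random real hypersurfaces and determinants of random symmetric matrices. \emph{J. Eur. Math. Soc.} 18 (2016).

\bibitem{GTT} A. Goel, K. D. Trinh and K. Tsunoda. Strong law of large numbers for Betti numbers in the thermodynamic regime. arXiv:1805.05032.

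\bibitem{GM} M. Goresky and R. MacPherson. \emph{Stratified Morse theory}. Springer, 1988.

\bibitem{HL} C. Hirsch and R. Lachi\`eze-Rey. Functional central limit theorem for topological functionals of Gaussian critical points. arXiv:2411.11429.

\bibitem{Ja} S. Janson. \emph{Gaussian Hilbert spaces}. Cambridge University Press, 1997.

\bibitem{Lin} Z. Lin. On the topology of Gaussian random zero sets. arXiv:2205.01065.

\bibitem{Mc} M. McAuley. Limit theorems for non-local functionals of smooth Gaussian fields via quasi-association. arXiv:2601.04002.

\bibitem{Mu} S. Muirhead. A sprinkled decoupling inequality for Gaussian processes and applications. \emph{Electron. J. Probab.} 28 (2023).

\bibitem{MRV} S. Muirhead, A. Rivera and H. Vanneuville, with an appendix by L. K\"ohler-Schindler. The phase transition for planar Gaussian percolation models without FKG. \emph{Ann. Probab.} 51 (2023).

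\bibitem{NS} F. Nazarov and M. Sodin. Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions. \emph{J. Math. Phys. Anal. Geom.} 12 (2016).

\bibitem{Ri} A. Rivera. High-dimensional monochromatic random waves approximate the Bargmann-Fock field. Preprint, 2021.

\bibitem{Sa} P. Sarnak. Topologies of the zero sets of random real projective hypersurfaces and of monochromatic waves. Lecture, 2017.

\bibitem{SW} P. Sarnak and I. Wigman. Topologies of nodal sets of random band-limited functions. \emph{Comm. Pure Appl. Math.} 72 (2019), 275--342.

\bibitem{So} M. Sodin. Lectures on random nodal portraits. In \emph{Probability and statistical physics in St. Petersburg}, Amer. Math. Soc., 2016.

\bibitem{Ta} V. Tassion. Crossing probabilities for Voronoi percolation. \emph{Ann. Probab.} 44 (2016).

\bibitem{W} I. Wigman. On the expected Betti numbers of the nodal set of random fields. arXiv:1903.00538.

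\bibitem{YSA} D. Yogeshwaran, E. Subag and R. J. Adler. Random geometric complexes in the thermodynamic regime. \emph{Probab. Theory Related Fields} 167 (2017).

\end{thebibliography}

\end{document}
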